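\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\dn}{\mathrm{dim}_{\mathrm{nuc}}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\M}{\mathbb{M}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\epsilon}

\begin{document}
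\title{Lifting nuclear dimension through ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\theta$ be a $^*$-homomorphism into a $\Cs$-algebra with a separable ideal $J$ of topological dimension zero. We prove that the nuclear dimension of $\theta$ is at most the larger of the nuclear dimensions of $J$ and of $\theta$ modulo $J$. No condition is placed on the quotient or on the extension. We obtain the same bound for full extensions of separable nuclear $\Cs$-algebras by stabilised unital ones. For arbitrary extensions we lower the Winter--Zacharias bound by one.
\end{abstract}

\maketitle

\section{Introduction}
\renewcommand{\thetheorem}{\Alph{theorem}}

The covering dimension of a compact metric space is the larger of the dimensions of any closed subset and its complement. Nuclear dimension (\cite{WZ10}) extends covering dimension to $\Cs$-algebras, and for an extension
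\begin{equation}\label{eq:ext}
0\to J\to E\xrightarrow{\pi}B\to 0
\end{equation}
Winter and Zacharias proved the weaker statement
\begin{equation}\label{eq:WZ}
\max(\dn J,\dn B)\le\dn E\le\dn J+\dn B+1.
\end{equation}
Evington, Ng, Sims and White asked whether the classical formula survives.

\begin{question}[\cite{ENSW}]\label{q:main}
Is the first inequality in \eqref{eq:WZ} always an equality?
\end{question}

Brake and Winter settled the case of the Toeplitz algebra by making the ideal and the quotient share a colour (\cite{BW}). Their idea has since been combined with classification theorems for maps, with the following results.
\begin{center}\small
\begin{tabular}{|r|c|c|c|c|}
\hline
Paper&$J$&$B$&Extension&Bound on $\dn E$\\ \hline
\cite{Ea,Ev}&stable AF&nuclear, $\mathcal O_\infty$-stable&full&$1$\\
\cite{GT}&$\K$&$C(X)$&essential&$\max(1,\dim X)$\\
\cite{ENSW}&stable Kirchberg&$C(X)$&essential&$\max(1,\dim X)$\\
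\cite{EFS}&stable Kirchberg&separable&full&$\max(1,\mathrm{fdim}\,B)$\\
\cite{EFS}&stable&separable&full&$\max(\dn J+1,\mathrm{fdim}\,B)$\\ \hline
\end{tabular}
\end{center}
The last two rows are due to Evington, Faurot and Schafhauser. They involve the \emph{faithful} nuclear dimension $\mathrm{fdim}\,B$, which can exceed $\dn B$.

Nuclear dimension is also defined for maps (\cite{TW}), and we treat Question~\ref{q:main} as a lifting problem. Given $\theta\colon A\to E$, can a coloured approximation of $\pi\circ\theta$ be lifted without new colours? This problem has content even when $B$ has infinite nuclear dimension or is not nuclear, as for representations on Hilbert space modulo the compacts. The value of $\dn E$ says nothing in such cases.

A $\Cs$-algebra has \emph{topological dimension zero} if its primitive ideal space has a basis of compact open sets (\cite{BP}). Examples include all simple $\Cs$-algebras, all those with finitely many ideals, and all those of real rank zero. The extension \eqref{eq:ext} is \emph{full} if its Busby invariant sends non-zero elements to full elements of the corona algebra.

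\begin{theorem}\label{thm:main}
Consider an extension \eqref{eq:ext} with $J$ separable, and suppose that either
\begin{enumerate}[(i)]
\item $J$ has topological dimension zero, or
\item $J\cong D\otimes\K$ with $D$ unital, $B$ is separable and nuclear, and the extension is full.
\end{enumerate}
Then every $^*$-homomorphism $\theta\colon A\to E$ satisfies
\begin{equation}\label{eq:main}
\dn\theta\le\max(\dn J,\ \dn(\pi\circ\theta)).
\end{equation}
In case (i), if $\dn J$ is finite then it can be replaced by $1$ in \eqref{eq:main}.
\end{theorem}

Since $\dn(\pi\circ\theta)\le\dn\theta$ always holds, an ideal as in (i) with finite nuclear dimension gives $\dn\theta=\dn(\pi\circ\theta)$ whenever the right-hand side is non-zero. For $\theta=\id_E$ we obtain the following.

\begin{corollary}\label{cor:main}
Under either hypothesis of Theorem~\ref{thm:main},
\[\dn E=\max(\dn J,\dn B).\]
\end{corollary}

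Case (i) contains the main theorem of \cite{ENSW} and the rest of the first four rows of the table. It drops their assumptions of stability, fullness and essentiality, and all restrictions on the quotient. Case (ii) removes both the $+1$ and the faithfulness from the last row when the ideal has a full projection. This includes $J=C(\mathbb T)\otimes\K$, which \cite{EFS} singles out as a difficulty.

We do not prove \eqref{eq:main} for all extensions. However, we improve the upper bound in \eqref{eq:WZ}, which is recorded in \cite{EFS} as the best known in general.

\begin{theorem}\label{thm:sum}
For every extension \eqref{eq:ext} and every completely positive contraction $\eta\colon A\to E$,
\[\dn\eta\le\dn J+\dn(\pi\circ\eta).\]
In particular, $\dn E\le\dn J+\dn B$.
\end{theorem}

The proofs use no classification theorem for maps. We first lift the colours of $\pi\circ\theta$ so that they add up to $\theta$, and then repair each colour separately inside $J$. The repair leaves a small defect, which is absorbed by a summand with almost full spectrum.

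Several ingredients have earlier sources. Merging a fine approximation into a coarse one is the classical proof of the sum theorem, and appears for decomposition rank in \cite{KW}. The use of full-spectrum elements to produce two colours comes from \cite{MS,BBSTWW}. Absorbing an unwanted term into one colour is the strategy of \cite{Ea,Ev,ENSW,EFS}, and we implement it by a shift in the manner of \cite{Vo}. Our tracial estimates follow the geometric series method of \cite{Wi12} (see also \cite{RT}), and their outcome is a non-simple relative of the tracial approximations in \cite{FL}. The recent theorem that separable nuclear $\mathcal Z$-stable algebras have nuclear dimension at most one (\cite{OAI}) is related but is not used.

Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:machinery} develops the tools and proves Theorem~\ref{thm:sum}. The two cases of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:zero} and~\ref{sec:full}.

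\numberwithin{theorem}{section}
\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}
\section{Preliminaries}\label{sec:prelims}

We write $A^\sim$ for the forced unitisation, $\her(x)$ for the hereditary subalgebra generated by a positive element $x$, and $\precsim$ for Cuntz subequivalence. Completely positive and contractive is abbreviated to c.p.c. Ultrapowers $E_\omega$ are taken along a fixed free ultrafilter on $\N$, and we use Kirchberg's $\e$-test (\cite{Ki}) for diagonal arguments.

If $L\triangleleft E$ and $E_0\subseteq E$ is a separable subalgebra, an almost idempotent quasicentral approximate unit gives positive contractions
\begin{equation}\label{eq:qc}
e_0,e\in L_\omega\cap E_0',\qquad ee_0=e_0,\qquad \|(1-e_0)x\|\le\|x+L\|\quad(x\in E_0).
\end{equation}

A map $\eta\colon A\to E$ has \emph{nuclear dimension at most $n$} if it is a point-norm limit of sums $\sum_{i=0}^n\phi_i\psi_i$, where $\psi_i\colon A\to F_i$ is c.p.c., $F_i$ is finite-dimensional, and $\phi_i\colon F_i\to E$ is c.p.c.\ order zero. The letters $\psi$ and $\phi$ always denote maps of these two kinds. By Arveson's extension theorem, nuclear dimension can be tested on separable subalgebras of the domain, so \emph{we assume throughout that $A$ is separable}. A \emph{test set} is a finite set of self-adjoint contractions.

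Order zero contractions with finite-dimensional domain lift along quotient maps (\cite[Proposition~1.2.4]{Wi09}). Given such a map $\phi\colon F=\bigoplus_j\M_{r_j}\to E$, put $\kappa_j=\phi(e^{(j)}_{11})$. The structure theorem of \cite{WZ09} gives an identification
\[
\her(\phi(1))=\bigoplus_j\M_{r_j}\otimes\her(\kappa_j),\qquad \phi(x)=\sum_jx_j\otimes\kappa_j,
\]
in which $e^{(j)}_{11}\otimes y=y$. For $x\in F$ and $y\in\bigoplus_j\her(\kappa_j)$ we write $x\otimes y=\sum_jx_j\otimes y_j$.

\begin{definition}
For a test set $\F$ and a map $\eta\colon A\to E$, let
\[\Delta_\F(\eta)=\inf_{\phi,\psi}\ \max_{a\in\F}\|\eta(a)-\phi\psi(a)\|.\]
A map $A\to E_\omega$ is \emph{monochromatic} if it is induced by a sequence $(\phi_k\psi_k)_k$.
\end{definition}

A map induced by c.p.c.\ maps $\eta_k$ is monochromatic exactly when $\lim_{k\to\omega}\Delta_\F(\eta_k)=0$ for all $\F$. To prove $\dn\eta\le n$, it suffices to approximate $\eta$ pointwise in $E_\omega$ by sums of $n+1$ monochromatic maps. The next lemma is a variant of \cite[Proposition~2.5]{WZ10}; compare \cite[Section~2]{EFS}.

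\begin{lemma}\label{lem:move}
Let $\eta\colon A\to\M_s(E)_\omega$ be monochromatic, and let $x\in\M_{1,s}((E^\sim)_\omega)$ be a contraction with $x^*x\eta(a)=\eta(a)$ for all $a$. Then $x\eta(\cdot)x^*$ is monochromatic. Consequently, a finite sum of monochromatic maps with orthogonal ranges is monochromatic.
\end{lemma}

\begin{proof}
Fix a test set and $\e\in(0,1)$. Choose a positive contraction $u\in A$ with $u^{1/2}au^{1/2}$ close to $a$ on the test set. Pass to a suitable coordinate and precompose the downward map with $u^{1/2}\cdot u^{1/2}$. We then have $\psi\colon A^\sim\to F$, $\phi\colon F\to\M_s(E)$ and a contraction $x$ with $\|(1-x^*x)\phi(p)\|\le\e^3$, where $p=\psi(1)$. We must approximate $x\phi\psi(\cdot)x^*$.

Let $q=\chi_{[\e,1]}(p)$, $\psi'=q\psi(\cdot)q$, and $\phi'(b)=b\otimes(\kappa-\e)_+$ for $b\in qFq$. Then $\|\phi'\psi'-\phi\psi\|\le3\e^{1/2}$. The element $\min(\e^{-2}\phi(p),1)$ is a unit for the range of $\phi'$, so $z=x\phi'(1)^{1/2}$ satisfies
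\[(1-\e)\phi'(1)\le z^*z\le\phi'(1).\]
If $z=v|z|$ is the polar decomposition, then $v\phi'(\cdot)v^*$ is therefore a c.p.c.\ order zero map into $\her(zz^*)\subseteq E$. As $\|v\phi'(1)^{1/2}-z\|\le\e^{1/2}$, it is within $2\e^{1/2}$ of $x\phi'(\cdot)x^*$.

For the last statement, take the direct sum of the maps, and let $x$ be a row of orthogonal positive contractions acting as units on their ranges.
\end{proof}

\begin{definition}
Let $\theta\colon A\to E$ be a $^*$-homomorphism. An \emph{$(\F,\e)$-tile for $\theta$} is an element $h=\phi(p)$, with given maps $\psi\colon A^\sim\to F$ and $\phi\colon F\to E$ and $p=\psi(1)$, such that
\[\|\theta(a)h-\phi\psi(a)\|<\e,\qquad a\in\F.\]
A tile \emph{in} $D$ is a tile for $\id_D$.
\end{definition}

Taking adjoints shows that $\|[h,\theta(a)]\|<2\e$ for $a\in\F$.

\begin{lemma}\label{lem:tiles}
If $\dn\theta\le m$, then for all $\F$ and $\e$ there are $(\F,\e)$-tiles $h_0,\dots,h_m$ with $\sum_ih_i\le1$ and $\|(1-\sum_ih_i)\theta(a)\|<\e$ for $a\in\F$.
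\end{lemma}

\begin{proof}
Write $\theta=\sum_i\eta_i$ in $E_\omega$ with each $\eta_i$ monochromatic. In a faithful representation of $E_\omega$, the Radon--Nikodym theorem \cite[Theorem~1.4.2]{Ar} gives $\eta_i=T_i\theta$ with $T_i\in\theta(A)'$. Hence $\theta(a)\eta_i(u)=\eta_i(au)$ for $a,u\in A$. Take $u$ far along an approximate unit, with $\|u\|<1$. Precompose the downward maps with $u^{1/2}\cdot u^{1/2}$ and pass to a suitable coordinate.
\end{proof}

\begin{lemma}\label{lem:reshape}
Let $\nu,\e>0$, and let $\mathcal E$ be a finite set of continuous functions $[0,1]\to[0,1]$ vanishing near $0$. There is $\delta>0$ such that the following holds for every $(\F,\delta)$-tile. Choose $f_j\in\mathcal E$ for each block, and put
\[f(p)=(f_j(p_j))_j,\qquad g_j(t)=(f_j(t)/t)^{1/2},\qquad\psi^f=g(p)\psi(\cdot)g(p).\]
Then for every contraction $y\in\bigoplus_j\her((\kappa_j-\nu)_+)$,
\[\|\theta(a)(f(p)\otimes y)-\psi^f(a)\otimes y\|<\e,\qquad a\in\F.\]
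So $f(p)\otimes y$ commutes with $\theta(\F)$ up to $2\e$, and it is an $(\F,\e)$-tile if $y\ge0$.
\end{lemma}

\begin{proof}
Write $y=\kappa y'$ with $\|y'\|\le1/\nu$. Multiplying the tile inequality on the right by $g(p)^2\otimes y'$ puts $\theta(a)(f(p)\otimes y)$ within $\delta\nu^{-1}\max_j\|g_j\|^2$ of $\psi(a)g(p)^2\otimes y$. Also $p\psi(a)\otimes\kappa^2$ is within $\delta$ of the self-adjoint element $h\theta(a)h$. Thus $\|[p_j,\psi(a)_j]\|\le2\delta/\nu^2$ whenever $y_j\ne0$, and the claim follows for small $\delta$.
\end{proof}

Let $S\subseteq D_\omega$ be a separable subalgebra. Choosing a sufficiently accurate tile in $D$ at each coordinate gives induced maps $\Psi\colon S^\sim\to G=\prod_{k\to\omega}F_k$ and $\Phi\colon G\to D_\omega$, and an element $h=\Phi\Psi(1)$, such that
\[\Phi\Psi(x)=xh=hx,\qquad x\in S^\sim.\]
We call $h$ a \emph{tile for $S$}. We may assume that $\Psi$ is order zero. Indeed,
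\[\Phi(1)\Phi\big(\Psi(x)\Psi(y)-\Psi(1)\Psi(xy)\big)=0,\]
so it suffices to discard the blocks of $F_k$ with $\|\kappa_j\|<\nu_k$, where $\nu_k\to0$ slowly enough. This does not change $\Phi\Psi$. If $\dn D\le m$, Lemma~\ref{lem:tiles} gives $m+1$ tiles for $S$ whose sum acts as a unit on $S$.

Topological dimension zero and bounds on nuclear dimension pass to hereditary subalgebras and quotients. We also use the following results.
\begin{enumerate}[(P1)]
\item Two commuting self-adjoint elements in an ultraproduct of finite-dimensional $\Cs$-algebras lift to commuting self-adjoint sequences (Lin's theorem, \cite{Lin}).
\item A separable type I $\Cs$-algebra of topological dimension zero is AF (\cite{BE}).
\item If $D$ is separable, $\dn D\le m$, and all irreducible representations of $D$ have dimension at least $R$, then $D$ has $(m+1)$-coloured approximations whose matrix blocks all have size at least $R$ (\cite[Proposition~3.4]{WZ10}).
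\item Let $\dn D\le m$ and $x,y_0,\dots,y_m\in D_+$. If $d_\tau(x)\le\frac12d_\tau(y_i)$ for all $i$ and all lower semicontinuous $[0,\infty]$-valued traces $\tau$, then $x\precsim y_0\oplus\dots\oplus y_m$. Here $d_\tau(x)=\lim_k\tau(x^{1/k})$. This is \cite[Theorem~1.3 and Section~2]{Ro}, as quasitraces on exact algebras are traces (see \cite[Section~4]{ERS}).
\end{enumerate}

\section{Machinery of proof}\label{sec:machinery}

Suppose that $z$ is approximately central and that $z\theta$ needs only one colour modulo $J$. In Section~\ref{sub:merge} we show that $z(1-d)\theta$ needs only one colour in $E$, where the defect $d$ is the part of an approximate unit of $J$ that a single tile misses. In Section~\ref{sub:large} we make $d$ small in the Cuntz semigroup. In Section~\ref{sub:absorb} we show that a small defect can be absorbed.

\subsection{Merging a tile into a colour}\label{sub:merge}

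\begin{lemma}\label{lem:Lin}
Let $G$ be an ultraproduct of finite-dimensional $\Cs$-algebras, let $F$ be finite-dimensional, and let $\xi\colon F\to G$ be c.p.c.\ order zero. For each self-adjoint $s\in G\cap\xi(F)'$ there is a projection $q\in G\cap\xi(F)'$ with $qs_+=s_+$ and $qs_-=0$.
\end{lemma}

\begin{proof}
By the $\e$-test, it suffices to achieve $\|[q,\xi(x)]\|\le2\e\|x\|$ for a given $\e>0$. Lifting $\xi$ and taking supporting homomorphisms at each coordinate gives a $^*$-homomorphism $\rho\colon F\to G$, commuting with $\xi(1)$, such that $\xi=\xi(1)\rho$. Let $f\in C_0(0,1]$ be positive and equal to $1$ on $[\e,1]$.

For each block $j$, the elements $\kappa_j=\xi(e^{(j)}_{11})$ and $f(\kappa_j)s$ commute and lie in the corner cut out by $\rho(e^{(j)}_{11})$. Lift them to commuting sequences in that corner by (P1). Their joint spectral projections for $[\e,\infty)\times\mathbb R$ and $[\e,\infty)\times(0,\infty)$ define projections $c_j\ge q_j$. Both commute with $\kappa_j$, and $\|(1-c_j)\kappa_j\|\le\e$. Since $f(\kappa_j)c_j=c_j$, both commute with $s$, and $q_js=c_js_+$. Put
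\[c=\sum_{j,a}\rho(e^{(j)}_{a1})c_j\rho(e^{(j)}_{1a}),\qquad q'=\sum_{j,a}\rho(e^{(j)}_{a1})q_j\rho(e^{(j)}_{1a}).\]
These projections commute with $\xi(F)$. In both formulas $\rho$ may be replaced by $f(\xi)$, so they also commute with $s$, and $q's=cs_+$. Spectral projections of a lift of $(1-c)s$ give a projection $q''\le1-c$ with $q''s=(1-c)s_+$. As $\|(1-c)\xi(1)\|\le\e$, we can take $q=q'+q''$.
\end{proof}

\begin{proposition}\label{prop:merge}
Let $J\triangleleft E$, let $\eta\colon A\to E$ be c.p.c., and let $\psi\colon A\to F$ and $\phi\colon F\to E$ be given. Let $E_0\subseteq E$ be a separable subalgebra containing the ranges of $\eta$ and $\phi$. Let $e_0,e\in J_\omega\cap E_0'$ be positive contractions with $ee_0=e_0$, and let $h\in J_\omega$ be a tile for $S=\Cs(e_0E_0^\sim,eE_0^\sim)$. Then $d=e(1-h)$ commutes with $E_0$, and
\[(1-d)\big(e_0\eta+(1-e_0)\phi\psi\big)\]
is monochromatic.
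\end{proposition}

\begin{proof}
For $x\in E_0$ we have $ehx=h(ex)=(ex)h=xeh$, which gives the first claim. Let $\Psi,\Phi$ be the maps belonging to $h$, with $\Psi$ order zero. The elements $\Psi(e_0)$ and $\Psi(e-e^2)$ are orthogonal, and they commute with the range of the order zero map $\xi=\Psi(e\phi(\cdot))$. Lemma~\ref{lem:Lin} gives a projection $q$, commuting with $\xi(F)$, that acts as a unit on $\Psi(e_0E_0)$ and annihilates $\Psi((e-e^2)E_0)$. If $\rho$ is the supporting homomorphism of $\Phi$, then for $x\in E_0$,
\begin{equation}\label{eq:orth}
(1-e)\Phi(\Psi(ex)q)=(e-e^2)xh\rho(q)=\Phi\big(\Psi((e-e^2)x)q\big)=0.
\end{equation}

Put $\eta'=e_0\eta+(1-e_0)\phi\psi$. Then
\[\Psi(e\eta'(a))=\xi\psi(a)+\Psi\big(e_0(\eta(a)-\phi\psi(a))\big),\]
so this element commutes with $q$ and its $(1-q)$-part is $(1-q)\xi\psi(a)$. Since $1-d=(1-e)+eh$, we obtain $(1-d)\eta'=\eta_1+\phi_1\psi$, where
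\[\eta_1(a)=\Phi\big(q\Psi(e\eta'(a))q\big),\qquad\phi_1(x)=(1-e)\phi(x)+\Phi((1-q)\xi(x)).\]
The map $\eta_1$ is monochromatic by its form. The map $\phi_1$ is completely positive and satisfies $\phi_1(x)\le(1-d)\phi(x)\le\phi(x)$ for $x\ge0$. So it is c.p.c.\ order zero, and lifting it shows that $\phi_1\psi$ is monochromatic. The ranges of $\eta_1$ and $\phi_1$ are orthogonal by \eqref{eq:orth} and because $\Phi$ is order zero. Now apply Lemma~\ref{lem:move}.
\end{proof}

\begin{corollary}\label{cor:AF}
If $J$ is AF, then $\Delta_\F(\eta)=\Delta_\F(\pi\circ\eta)$ for every c.p.c.\ map $\eta\colon A\to E$ and every test set $\F$.
\end{corollary}

\begin{proof}
Lift the order zero map in an approximation of $\pi\circ\eta$, and take $e_0,e$ as in \eqref{eq:qc}. Since $\dn J=0$, Proposition~\ref{prop:merge} can be applied with $d=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
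Let $m=\dn J$ and $n=\dn(\pi\circ\eta)$ be finite. Approximate $\pi\circ\eta$ within $\e$ on $\F$ using $n+1$ colours, and lift the order zero maps to obtain $\phi_i\psi_i\colon A\to E$. Let $E_0$ be generated by the ranges of $\eta$ and the $\phi_i$, and take $e_0,e$ as in \eqref{eq:qc}. The maps
\[\eta_0=e_0\eta+(1-e_0)\phi_0\psi_0,\qquad\eta_i=(1-e_0)\phi_i\psi_i\quad(1\le i\le n)\]
have sum within $\e$ of $\eta$ on $\F$. Choose tiles $h_0,\dots,h_m$ for $\Cs(e_0E_0^\sim,eE_0^\sim)$ with $\sum_jeh_j=e$, and put $d=e(1-h_0)$. Then
\[\sum_{i=0}^n(1-d)\eta_i+\sum_{j=1}^meh_j\eta\]
is within $\e$ of $\eta$ on $\F$. The first $n+1$ terms are monochromatic by Proposition~\ref{prop:merge}. The other $m$ terms equal $\Phi_j\Psi_j(e\eta(\cdot))$, so they are monochromatic too.
\end{proof}

\subsection{Tiles with small complement}\label{sub:large}

In this subsection $D$ is separable, has topological dimension zero, and satisfies $\dn D\le m<\infty$. Let $T$ be the weak$^*$-compact set of positive tracial functionals on $D$ of norm at most one, extended normally to $D^{**}$. Sequences in $T$ induce the \emph{limit traces} on $D_\omega$.

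Let $D_R$ be the intersection of the kernels of the irreducible representations of dimension less than $R$. Then (P3) applies to $D_R$, and $D/D_R$ is AF by (P2).

\begin{lemma}\label{lem:thin}
Let $x\in D_R$ be a positive contraction, $\ell\in\N$ and $\e>0$. There is a positive contraction $y\in\her(x)$ with $y\le x+\e1$ such that, for all $\tau\in T$,
\[
\Big|\tau(y)-\frac{\tau(x)}\ell\Big|\le\frac{m+2}R,\quad
\tau(y^2)\ge\frac{\tau(x^2)}{\ell(m+1)}-\frac{m+2}R,\quad
d_\tau(y)\le\frac{m+1}\ell d_\tau(x).
\]
\end{lemma}

\begin{proof}
Use (P3) to approximate $x$ within a small $\delta$ by $\sum_{i=0}^mx_i$, where $x_i=\phi_i\psi_i(x)$. In each block, list the eigenvalues of $\psi_i(x)$ in decreasing order. Keep those in positions $\ell,2\ell,\dots$ and replace the others by zero. Applying $\phi_i$ gives a positive element $y_i\le x_i$.

A decreasing list of non-negative numbers satisfies $0\le\frac1\ell\sum_sa_s-\sum_sa_{s\ell}\le a_1$. The blocks of one colour satisfy $\sum_jd_\tau(\kappa_j)\le1/R$. Hence
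\begin{equation}\label{eq:thin}
0\le\tfrac1\ell\tau(f(x_i))-\tau(f(y_i))\le1/R
\end{equation}
for every increasing $f\colon[0,1]\to[0,1]$ with $f(0)=0$. We also have
\[\tau\big((\textstyle\sum_iy_i)^2\big)\ge\sum_i\tau(y_i^2),\qquad(m+1)\sum_i\tau(x_i^2)\ge\tau\big((\sum_ix_i)^2\big).\]
Taking $f(t)=t$ and $f(t)=t^2$ shows that, for small $\delta$, the element $\sum_iy_i$ satisfies the first two estimates with $1/(2R)$ to spare.

Since $x_i\le x+\delta1$, we have $(x_i-\delta)_+\precsim x$. So \eqref{eq:thin} with $f=\chi_{(\delta,1]}$ gives the third estimate for $y'=\sum_i(y_i-\delta)_+$. Put $g=\min(x/\delta,1)$ and $y=(1+\delta)^{-1}gy'g$. Then $y\precsim y'$. As $y'\le x+\delta1$, we have $y\le x+\delta1$ and $\|y-\sum_iy_i\|=O(\delta^{1/2})$.
\end{proof}

\begin{lemma}\label{lem:unit}
For every $x\in D$ and $\e>0$ there is a positive contraction $y\in D$ with $\|x-yx\|<\e$ and $\tau(y-y^2)<\e$ for all $\tau\in T$.
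\end{lemma}

\begin{proof}
For $u\in D_{\mathrm{sa}}-1$, let $\alpha(u)=\sup_{\tau\in T}\tau(\chi_{\{0\}}(u))$. Applying compactness of $T$ to a decreasing family of bump functions of $u$ gives
\begin{equation}\label{eq:Dini}
\lim_{\nu\to0}\ \sup_{\tau\in T}\tau(\chi_{[-\nu,\nu]}(u))=\alpha(u).
\end{equation}
We claim that the elements with $\alpha(u)<\e$ are dense. Put $\ell=8(m+1)$ and $\gamma=1/(16\ell)$, and choose $R$ with $(m+2)/R\le\e/(4\ell)$. As $D/D_R$ is AF, we may start with $u$ invertible modulo $D_R$. It suffices to show that if $\alpha=\alpha(u)\ge\e$, then there are arbitrarily small perturbations $u'\in u+D_R$ with $\alpha(u')\le(1-\gamma)\alpha$.

For small $\nu$, the element $b=(1-|u|/\nu)_+$ lies in $D_R$, and $P=\chi_{[-\nu,\nu]}(u)$ satisfies $\tau(P)\le(1+\gamma)\alpha$ on $T$. Let $z\in\her(b)$ be given by Lemma~\ref{lem:thin}, and put $u'=u+\nu z/\gamma$. Since $z=PzP$, the kernel projection $Q$ of $u'$ lies under $P$. Fix $\tau\in T$.

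Suppose that $\tau(\chi_{\{0\}}(u))\le\alpha/2$. A vector killed by $u'$ and $z$ is killed by $u$, so
\[\tau(Q)\le\tau(\chi_{\{0\}}(u))+d_\tau(z)\le\alpha/2+\tau(P)/8\le3\alpha/4.\]
Otherwise $\tau(b)\ge\alpha/2$, and so $\tau(z)\ge4\gamma\alpha$. Then $Z=\chi_{(\gamma,1]}(z)\le P$ satisfies $\tau(Z)\ge\tau(z)-\gamma\tau(P)\ge2\gamma\alpha$. We have $\langle u'\zeta,\zeta\rangle>0$ for every non-zero vector $\zeta$ in the range of $Z$. Thus $Q\wedge Z=0$, and $\tau(Q)\le\tau(P)-\tau(Z)\le(1-\gamma)\alpha$. This proves the claim.

Now choose $u$ with $\alpha(u)<\e$ close to $2e-1$, where $e$ is far along an approximate unit, so that $\|(1-u)x\|<\e/2$. Let $y=\min(u_+/\nu,1)$. For small $\nu$, \eqref{eq:Dini} gives $\tau(y-y^2)<\e$, and $(1-y)^2\le4(1-u)^2$ gives $\|x-yx\|<\e$.
\end{proof}

\begin{lemma}\label{lem:round}
For $\e>0$ there is $\delta>0$ such that for every $(\G,\delta)$-tile $h$ in $D$ there is a $(\G,\e)$-tile $h'$ with $\|h-h'h\|<\e$ and $\tau(h'-h'^2)<\e$ for all $\tau\in T$.
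\end{lemma}

\begin{proof}
Let $\nu=\e/4$ and $N>2/\e$. Let $\mathcal E$ consist of $N$ continuous functions $f\colon[0,1]\to[0,1]$, vanishing near $0$ and equal to $1$ on $[\nu,1]$, such that the functions $f-f^2$ have disjoint supports. Take $\delta$ from Lemma~\ref{lem:reshape}.

For each block of $h$, some $f_j\in\mathcal E$ makes the normalised trace of $(f_j-f_j^2)(p_j)$ at most $1/N$. Apply Lemma~\ref{lem:unit} to $(\kappa_j-\nu)_+$ in $\her((\kappa_j-\nu)_+)$, with tolerance $\nu/\sum_jr_j$, to obtain $y_j$. Then $h'=f(p)\otimes y$ satisfies $\|h-h'h\|\le3\nu$. The trace estimate follows from
\[h'-h'^2=(f-f^2)(p)\otimes y+f(p)^2\otimes(y-y^2).\qedhere\]
\end{proof}

Suppose that $w\in D_\omega\cap D'$ is a positive contraction and that all limit traces vanish on $w-w^2$. Then there is a positive contraction $w^+\in D_\omega\cap D'$ with
\begin{equation}\label{eq:plus}
w^+w=w,\qquad\tau(w^+-w)=0\text{ for all limit traces }\tau.
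\end{equation}
Indeed, $0\le\min(t/\nu,1)-t\le(t-t^2)/\nu$ on $[0,1]$, so we can represent $w^+$ by $\min(w_k/\nu_k,1)$ with $\nu_k\to0$ slowly enough.

\begin{lemma}\label{lem:split}
There are $\gamma>0$ and pairwise orthogonal positive contractions $w,o_0,o_1\in(D^\sim)_\omega\cap D'$ such that $w$ is a tile for $D$ and
\[\tau(b(w+o_i))\ge\gamma\tau(b)\]
for $i=0,1$, all $b\in D_+$ and all limit traces $\tau$.
\end{lemma}

\begin{proof}
First, for all $R$, $\G$ and $\e$ there is a $(\G,\e)$-tile $w$ with
\begin{equation}\label{eq:low}
\sup_{\tau\in T}\tau(w-w^2)\le\e,\qquad\|(1-w)b+D_R\|<\e\quad(b\in\G).
\end{equation}
To see this, take a finite-dimensional $F\subseteq D/D_R$ almost containing the image of $\G$. Let $\psi\colon D^\sim\to F$ be the unital map given by a conditional expectation onto $F$. Lift the inclusion of $F$ to an order zero map, multiply it by $1-e_0$ from \eqref{eq:qc} for the ideal $D_R$, and pass to a coordinate. This gives a tile, as accurate as we wish, whose image in $D/D_R$ is close to $1_F$. Lemma~\ref{lem:round} then gives $w$.

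Put $\ell=2(m+1)^2$, and fix $\G$ and $\e$. Let $h_0,\dots,h_m$ be tiles from Lemma~\ref{lem:tiles}, accurate enough for Lemma~\ref{lem:reshape} with $\nu=\e$ and $f(t)=(t-\e)_+$. Index all their blocks by $j$, and put $K_j=(\kappa_j-\e)_+$. Choose $R$ with $(m+2)\sum_jr_j<\e R$.

Now choose $w$ as in \eqref{eq:low}, for a larger test set and a much smaller tolerance. We arrange that $w$ almost commutes with each $e_{a1}\otimes K_j^{1/2}$, and that $K_j^{1/2}(1-w)K_j^{1/2}$ is close to a positive contraction $x_j\in D_R\cap\her(K_j)$. Let $y_j$ be obtained from $x_j$ by Lemma~\ref{lem:thin}. Summing over the blocks of $h_c$, put
\[X_c=\sum_jf(p_j)\otimes x_j,\qquad Y_c=\sum_jf(p_j)\otimes y_j.\]
For positive $b\in\G$ and $\tau\in T$, Lemma~\ref{lem:reshape} puts $\tau(bY_c)$ and $\tau(bY_c^2)$ within $\e$ of
\[\sum_j\Tr(\psi^f(b)_j)\,\tau(y_j)\quad\text{and}\quad\sum_j\Tr(\psi^f(b)_jf(p_j))\,\tau(y_j^2)\]
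respectively, and likewise for $X_c$. The coefficients lie in $[0,r_j]$.

Let $\G$ increase and $\e\to0$, and use the same letters for the resulting elements of $C=(D^\sim)_\omega\cap D'$. Then $w$ is a tile for $D$, it commutes with each $h_c$, and $0\le Y_c\le X_c=h_c(1-w)$. For $b\in D_+$ and a limit trace $\tau$, the functional $\tau_b=\tau(b\,\cdot)$ is a positive trace on $C$, and
\[\tau_b(Y_c)=\frac{\tau_b(X_c)}\ell,\qquad\tau_b(Y_c^2)\ge\frac{\tau_b(X_c^2)}{\ell(m+1)}.\]
In the GNS representation of $\tau_b$, the element $P=1-w$ is a projection equal to $\sum_cX_c$. Hence $Y=\sum_cY_c$ satisfies $0\le Y\le P$ and
\[\tau_b(Y)=\frac{\tau_b(P)}\ell,\qquad\tau_b(Y^2)\ge\frac{\tau_b(P)}{\ell(m+1)^2}=\frac{2\tau_b(P)}{\ell^2}.\]

With $w^+$ as in \eqref{eq:plus}, let $o_0$ and $o_1$ be the positive and negative parts of
\[s=(1-w^+)\big(Y-\tfrac3{2\ell}\big)(1-w^+).\]
Both are orthogonal to $w$. In the GNS representation, $s=Y-\frac3{2\ell}P$, so $o_0\ge Ys$ and $o_1\ge-s$. Thus $\tau_b(o_0)\ge\tau_b(P)/(2\ell^2)$ and $\tau_b(o_1)\ge\tau_b(P)/(2\ell)$. We can take $\gamma=1/(2\ell^2)$.
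\end{proof}

\begin{proposition}\label{prop:large}
For every test set $\G\subseteq D_+$ and $\e>0$ there is a $(\G,\e)$-tile $h$ in $D$ with $\tau(b(1-h))<\e$ for all $b\in\G$ and $\tau\in T$.
\end{proposition}

\begin{proof}
Call $\beta\in[0,1]$ \emph{attainable} if for all such $\G$ and $\e$ some $(\G,\e)$-tile satisfies $\tau(bh)>\beta\tau(b)-\e$ on $\G\times T$. The attainable numbers form a closed set, and we must show that it contains $1$.

Let $h_0,h_1\in D$ be $(\G,\e)$-tiles, and take $w,o_0,o_1$ from Lemma~\ref{lem:split}. The map $a\mapsto wa+\sum_io_i\phi_i\psi_i(a)$ on $D^\sim$ is monochromatic by Lemma~\ref{lem:move}. On $\G$ it is at distance less than $\e$ from $a\mapsto ah$, where $h=w+o_0h_0+o_1h_1$. So $h$ is represented by $(\G,\e)$-tiles. For $b\in D_+$ and a limit trace $\tau$,
\[\tau(bh)\ge\tfrac12\sum_i\tau\big(b^{1/2}h_ib^{1/2}(w+o_i)\big)\ge\tfrac\gamma2\,\tau(b(h_0+h_1)).\]
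At a suitable coordinate, the resulting inequality holds uniformly on $\G\times T$ up to any prescribed error. Combining the $m+1$ tiles of Lemma~\ref{lem:tiles} in this way, one at a time, shows that $c=(\gamma/2)^m$ is attainable.

Now let $\beta$ be attainable. By Lemma~\ref{lem:round} there is a tile $h\in D_\omega$ for $D$ with $\tau(bh)\ge\beta\tau(b)$ and $\tau(h-h^2)=0$ for all $b\in D_+$ and all limit traces. Take $h^+$ as in \eqref{eq:plus}. Choose a tile $h'$ for $S=\Cs(D,h^+)$ with $\tau(bh')\ge c\tau(b)$ for $b\in S_+$. By Lemma~\ref{lem:move}, $h+(1-h^+)h'$ is a tile for $D$, and
\[\tau\big(b(h+(1-h^+)h')\big)\ge\tau(bh)+c\,\tau(b(1-h))\ge(c+(1-c)\beta)\tau(b).\]
So $c+(1-c)\beta$ is attainable, and iterating finishes the proof.
\end{proof}

Call $b\in D_+$ \emph{wide in $D$} if it is a sum of $m+1$ pairwise orthogonal positive elements, each of which is full in $D$.

\begin{corollary}\label{cor:small}
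Let $S\subseteq D_\omega$ be a separable subalgebra, $e\in S$ a positive contraction, and $\mathcal B$ a finite set of wide elements. There is a tile $h$ for $S$ such that $e(1-h)$ is represented by positive contractions $d_k$ with $d_k\precsim b$ for all $b\in\mathcal B$.
\end{corollary}

\begin{proof}
At coordinate $k$ we need a tile for a finite set of positive contractions containing a representative $e_k$ of $e$. After a small perturbation this set lies in $D_0=\her((x-\nu)_+)$ for some $x\in D_+$ and $\nu>0$. Choose $K\in\N$ with $(x-\nu)_+\precsim y^{\oplus K}$ for each of the full summands $y$ of the elements of $\mathcal B$.

Proposition~\ref{prop:large} gives a tile $h_k$ in $D_0$, as accurate as required, with $\tau(e_k(1-h_k))\le\|\tau\|/(2kK)$ for all bounded traces on $D_0$. Its downward map extends to $D^\sim$. Put $d_k=(e_k^{1/2}(1-h_k)e_k^{1/2}-1/k)_+$. If $\tau$ is a lower semicontinuous trace on $D$ with $d_\tau(y)<\infty$, then $\|\tau|_{D_0}\|\le Kd_\tau(y)$. Hence $d_\tau(d_k)\le\frac12d_\tau(y)$, and (P4) applies.
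\end{proof}

\subsection{Absorbing the defect}\label{sub:absorb}

\begin{lemma}\label{lem:absorb}
Let $z,z',d,t_1,\dots,t_N$ be positive contractions in a unital $\Cs$-algebra $C$, and let $v_1,\dots,v_N\in C$. Suppose that
\begin{enumerate}[(a)]
\item $z$ and $z'$ commute, and $z-z'\in\her(d)$;
\item the $t_l$ are orthogonal to each other and to $z$ and $z'$;
\item $v_l^*v_l=d$ and $t_lv_l=v_l$ for all $l$.
\end{enumerate}
Put $s=\sum_l\frac lNt_l$. Then some unitary $U\in C$ satisfies
\[\|U(z'+s)U^*-(z+s)\|\le2/N.\]
\end{lemma}

\begin{proof}
Let $X(t)=\operatorname{diag}(t,\frac1N,\frac2N,\dots,1)$, with positions numbered $0,\dots,N$. There is a continuous path of unitaries $W(t)\in\M_{N+1}$ with
\[\|W(t)X(t)W(t)^*-X(0)\|\le1/N,\qquad t\in[0,1].\]
Indeed, let $W(l/N)$ move position $0$ to position $l$ and shift positions $1,\dots,l$ down by one. On $[\frac{l-1}N,\frac lN]$, follow $W(\frac{l-1}N)$ by a unitary path from the identity to the flip of positions $l-1$ and $l$.

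The unitary $u=W(z)^*W(z')$ satisfies $\|uX(z')-X(z)u\|\le2/N$. As a function on the joint spectrum of $z$ and $z'$, it equals $1$ wherever $z=z'$. So the entries of $u-1$ lie in $\her(|z-z'|)\subseteq\her(d)\cap\her(z+z')$.

In $C^{**}$, let $P$ be the support of $z+z'$, and let $\hat v_l$ be the partial isometry in the polar decomposition of $v_l$. Consider the row $V=(P,\hat v_1,\dots,\hat v_N)$. Then $V^*V$ is diagonal and acts as a unit on $u-1$, so $U=1+V(u-1)V^*$ is a unitary in $C$. Since $(x+s)V=VX(x)$ for $x=z,z'$, we get
\[U(z'+s)-(z+s)U=V\big(uX(z')-X(z)u\big)V^*.\qedhere\]
\end{proof}

For a $^*$-homomorphism $\theta\colon A\to E$, let $\mathcal C(\theta)$ be the quotient of $(E^\sim)_\omega\cap\theta(A)'$ by the annihilator of $\theta(A)$. Call a positive contraction $x\in\mathcal C(\theta)$ monochromatic if the map $x\theta$ is.

\begin{corollary}\label{cor:criterion}
Suppose that for every $N$ we can write $1=\sum_{i=0}^n(z_i+s_i)$ in $\mathcal C(\theta)$, where each pair $z_i,s_i$ arises as in Lemma~\ref{lem:absorb} with $z',t_1,\dots,t_N$ monochromatic. Then $\dn\theta\le n$.
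\end{corollary}

\begin{proof}
By Lemma~\ref{lem:move}, each $z_i'+s_i$ is monochromatic, as is any unitary conjugate of it. So $\theta$ is within $2(n+1)/N$ of a sum of $n+1$ monochromatic maps.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(i)}\label{sec:zero}

Let $J$ be separable of topological dimension zero with $m=\dn J<\infty$. Let $n\ge1$ satisfy $\dn(\pi\circ\theta)\le n$. We show that $\dn\theta\le n$. Together with Theorem~\ref{thm:sum}, which covers $m=0$, this proves case (i). We may assume $E$ is separable, by passing to the subalgebra generated by $J$, $\theta(A)$ and lifts of countably many approximations of $\pi\circ\theta$.

We encode the hypotheses of Corollary~\ref{cor:criterion} as finitely many strict inequalities and lift their solutions along a composition series of $J$. Absorption is used only once, at the end, so its error does not accumulate.

\subsection{A system of inequalities}

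Fix $N\in\N$, a test set $\F$ and $\e\in(0,1)$. For $x\ge0$ write $\theta_x=x^{1/2}\theta(\cdot)x^{1/2}$. There are positive contractions $g_0,\dots,g_n\in E$ such that, for $a\in\F$,
\begin{equation}\label{eq:g}
\|[g_i,\theta(a)]\|<\e,\quad\Big\|\Big(1-\sum_ig_i\Big)\theta(a)\Big\|<\e,\quad\Delta_\F(\pi\circ\theta_{g_i})<\e.
\end{equation}
Indeed, lift sufficiently accurate tiles for $\pi\circ\theta$ from Lemma~\ref{lem:tiles} to positive contractions $\tilde g_i$. With $e_0$ as in \eqref{eq:qc}, take a suitable coordinate of $e_0+(1-e_0)\tilde g_0$ and of $(1-e_0)\tilde g_i$ for $i\ge1$.

Let $f_0(t)=(t-\e)_+^{1/2}$. Choose continuous $f_1,f_2\colon[0,1]\to[0,1]$, vanishing near $0$, with $f_1f_0=f_0$ and $f_2f_1=f_1$. By Theorem~\ref{thm:sum}, $\dn\theta\le m+n$. Take tiles $h_0,\dots,h_{m+n}$ for $\theta$ from Lemma~\ref{lem:tiles}, with tolerance at most $\e$ and accurate enough for Lemma~\ref{lem:reshape} with $\nu=\e$ and $\mathcal E=\{f_0,f_1,f_2\}$. Index all their blocks by $j$, and put
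\[K_j=(\kappa_j-\e)_+,\qquad H_j=\her(K_j),\qquad\Omega=\{0,\dots,n\}\times\{1,\dots,N\}.\]

To a family $y$ of positive contractions $y_{j,\alpha}\in H_j$, $\alpha\in\Omega$, we associate
\begin{equation}\label{eq:tw}
\begin{gathered}
t_\alpha=\sum_jf_1(p_j)\otimes f_1(y_{j,\alpha}),\qquad w_\alpha=\sum_jf_2(p_j)\otimes f_2(y_{j,\alpha}),\\
s_i=\sum_{l=1}^N\tfrac lNt_{(i,l)},\qquad w_i=\sum_{l=1}^Nw_{(i,l)},\qquad w=\sum_{i=0}^nw_i.
\end{gathered}
\end{equation}
With $\beta(t)=\min(\max(t,0),1)$ and indices modulo $n+1$, put
\begin{equation}\label{eq:z}
z_i=\beta\big((1-w)_+^{1/2}g_i(1-w)_+^{1/2}+w_{i-1}-s_{i-1}\big).
\end{equation}
Thus $w_i$ reserves room for $s_i$ in colour $i$, and the unused part of that room goes to the next colour.

Fix $\delta>0$. A \emph{solution} consists of such a family $y$, elements $v_{j,\alpha}\in H_j$, and a positive contraction $d\in E$ satisfying:
\begin{enumerate}[(S1)]
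\item $\|(1_{r_j}\otimes y_{j,\alpha})(1_{r_{j'}}\otimes y_{j',\alpha'})\|<\delta$ whenever $(j,\alpha)\ne(j',\alpha')$;
\item $\|(1-y_{j,\alpha})v_{j,\alpha}\|<\delta$ and $\|v_{j,\alpha}^*v_{j,\alpha}-K_j^{1/2}dK_j^{1/2}\|<\delta$;
\item $\|[d,x]\|<\delta$ for $x\in\theta(\F)$, for $x=e_{a1}\otimes K_j^{1/2}$, and for $x=z_i$;
\item $\Delta_\F(\theta_{z_i'})<\e$ for each $i$, where $z_i'=z_i^{1/2}(1-d)z_i^{1/2}$.
\end{enumerate}
These conditions make sense in any quotient of $E$, using the images of the fixed data. By \eqref{eq:g}, taking $y$, $v$ and $d$ to be zero gives a solution in $E/J$.

\subsection{Lifting solutions}

Call an ideal $L\subseteq J$ \emph{good} if either it is AF, or there are positive contractions $y'_{j,\alpha}\in H_j\cap L$ satisfying (S1) with the following property: whenever $H_j\cap L\ne0$, each $y'_{j,\alpha}$ acts as a unit on an element $b_{j,\alpha}$ that is wide in $L$. The next two lemmas apply equally to $J/I\triangleleft E/I$ for any ideal $I\subseteq J$.

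\begin{lemma}\label{lem:good}
If $J\ne0$, then $J$ contains a non-zero good ideal.
\end{lemma}

\begin{proof}
Assume $J$ has no non-zero AF ideal. By (P2) it has no non-zero type I ideal. Let $R=(m+1)(|\Omega|(\sum_jr_j)^2+1)$. Consider the indices $j$ in turn. If $H_j\cap J\ne0$, then this algebra is not subhomogeneous, and we replace $J$ by the non-zero ideal generated by $(H_j\cap J)_R$. Afterwards we ignore those $j$ with $H_j\cap J=0$.

Fix an irreducible representation $\varrho$ of $J$ and extend it to $E$. The essential subspace of $\M_{r_j}\otimes H_j$ has the form $\C^{r_j}\otimes\mathcal H_j$, where $\dim\mathcal H_j\ge R$. Counting linear conditions, we can successively choose $(m+1)$-dimensional subspaces $\mathcal X_{j,\alpha}\subseteq\mathcal H_j$ such that the spaces $\C^{r_j}\otimes\mathcal X_{j,\alpha}$ are pairwise orthogonal. Kadison transitivity and functional calculus give pairwise orthogonal positive contractions $o_{j,\alpha}\in J$ acting as the identity on these spaces.

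We now argue as in excision (\cite{AAP}). Fix $(j,\alpha)$ and suppress the indices. Choose a positive contraction $c\in H\cap J$ acting as the identity on $\mathcal X$, and put
\[x=\frac1r\sum_{a=1}^r(e_{1a}\otimes c)\,o\,(e_{a1}\otimes c)\in H\cap J.\]
Then $0\le x\le c^2$, and $x$ acts as the identity on $\mathcal X$. Moreover,
\[1-c\le1-x,\qquad(e_{1a}\otimes c)(1-o)(e_{a1}\otimes c)\le r(1-x).\]
Hence every contraction $y$ in $Z=\her((x-1+\gamma)_+)$ satisfies $\|(1-c)y\|\le\gamma^{1/2}$ and $\|(1-o)(e_{a1}\otimes cy)\|\le(r\gamma)^{1/2}$. So $\|(1-o)(1_r\otimes y)\|\to0$ uniformly as $\gamma\to0$. For small $\gamma>0$, any family of positive contractions taken from the algebras $Z_{j,\alpha}$ therefore satisfies (S1).

Each $Z_{j,\alpha}$ acts irreducibly on a space containing $\mathcal X_{j,\alpha}$. So it contains $m+1$ pairwise orthogonal positive elements outside $\ker\varrho$. Choose a compact open neighbourhood of $\ker\varrho$ in the primitive ideal space of $J$ on which none of these finitely many elements vanishes. Let $L$ be the corresponding ideal.

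For each of these elements $b$, the algebra $\her(b)\cap L$ is full in $L$. Let $\tilde b$ be a strictly positive element of it. By compactness, $(\tilde b-\nu)_+$ is full in $L$ for small $\nu>0$. Summing over the $m+1$ elements belonging to $(j,\alpha)$, put
\[b_{j,\alpha}=\sum(\tilde b-\nu)_+,\qquad y'_{j,\alpha}=\sum\min(\tilde b/\nu,1).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:lift}
If $L$ is good and there is a solution in $E/L$, then there is a solution in $E$.
\end{lemma}

\begin{proof}
Lift the given solution to $(y,v,d)$. Choose $\gamma>0$ such that (S1)--(S3) hold modulo $L$ with $\delta-3\gamma$ in place of $\delta$. If $L$ is AF, put $y'=0$. Take $e_0,e\in L_\omega\cap E'$ as in \eqref{eq:qc}. We make three changes, none of which affects the images in $E/L$.

First consider $(1-e_0)y_{j,\alpha}+y'_{j,\alpha}$. Since $(1-e_0)L=0$, these are positive contractions. Each product in (S1) splits as an orthogonal sum of two terms of norm less than $\delta$. Replace $y$ by a suitable coordinate of the representing sequence $\beta(y^{1/2}(1-e_{0,k})y^{1/2}+y')$. Then (S1) holds in $E$, and
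\begin{equation}\label{eq:first}
\|(y_{j,\alpha}-y'_{j,\alpha})y'_{j,\alpha}\|<\gamma.
\end{equation}
From now on $y$, and hence each $z_i$, is fixed.

Second, replace $v_{j,\alpha}$ and $d$ by suitable coordinates of $(1-e_0)^{1/2}v_{j,\alpha}$ and $(1-e_0)d$. To stay inside $H_j$, factor $v_{j,\alpha}$ in $H_j$ and insert $(1-e_{0,k})^{1/2}$ between the factors. Now (S2) and (S3) hold in $E$ with $\delta-3\gamma$, and
\begin{equation}\label{eq:second}
\|v_{j,\alpha}^*y'_{j,\alpha}\|<\gamma.
\end{equation}

It remains to arrange (S4). Choose a tile $h\in L_\omega$ for $\Cs(e_0E^\sim,eE^\sim)$, and put $d'=e(1-h)$. If $L$ is AF, we choose $h$ with $d'=0$ and take $d'_k=0$. Otherwise, Corollary~\ref{cor:small} lets us choose $h$ so that $d'$ is represented by positive contractions $d'_k\in L$ with $d'_k\precsim b_{j,\alpha}$ for all the wide elements $b_{j,\alpha}$. Put
\[\tilde d_k=d+(1-d)^{1/2}d'_k(1-d)^{1/2}.\]
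The element $d'$ commutes with $E$, so $1-\tilde d=(1-d)(1-d')$. Thus (S3) holds for $\tilde d$. Replacing $d$ by $\tilde d$ changes $\theta_{z_i'}$ into $(1-d')\theta_{z_i'}$. Lift an approximation witnessing (S4) modulo $L$. By \eqref{eq:qc} and Proposition~\ref{prop:merge}, $(1-d')\theta_{z_i'}$ is at distance less than $\e$ on $\F$ from a monochromatic map. So (S3) and (S4) hold for $\tilde d_k$ for $\omega$-almost all $k$.

Let $c_{j,k}=K_j^{1/2}(\tilde d_k-d)K_j^{1/2}\in H_j\cap L$. If $L$ is AF or $H_j\cap L=0$, then $c_{j,k}=0$ and we put $v'_{j,\alpha,k}=0$. Otherwise $c_{j,k}\precsim b_{j,\alpha}$, so there is a contraction $v'_{j,\alpha,k}\in H_j$ with
\[v'^{\,*}_{j,\alpha,k}v'_{j,\alpha,k}=(c_{j,k}-\gamma)_+,\qquad v'_{j,\alpha,k}v'^{\,*}_{j,\alpha,k}\in\her(b_{j,\alpha}).\]
In both cases $y'_{j,\alpha}v'_{j,\alpha,k}=v'_{j,\alpha,k}$. Replace $v$ by $v+v'_k$ and $d$ by $\tilde d_k$. By \eqref{eq:first} and \eqref{eq:second}, the two errors in (S2) grow by at most $\gamma$ and $3\gamma$. This gives a solution for $\omega$-almost all $k$.
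\end{proof}

\begin{proposition}\label{prop:solution}
For every $\delta>0$ there is a solution in $E$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:good} and transfinite recursion give a composition series $(J_\mu)$ of $J$, starting from $J_0=0$, in which each $J_{\mu+1}/J_\mu$ is good in $E/J_\mu$. There is a solution in $E/J$, so there is a least $\mu$ for which $E/J_\mu$ has one. By Lemma~\ref{lem:lift}, $\mu$ is not a successor.

Suppose $\mu$ is a limit ordinal. Lift the solution to $E$, together with the order zero maps witnessing (S4). For every $x\in E$ we have $\|x+J_\mu\|=\inf_{\mu'<\mu}\|x+J_{\mu'}\|$. So our finitely many strict inequalities already hold at an earlier stage, a contradiction. Hence $\mu=0$.
\end{proof}

\subsection{Completing the proof}

Keep $N$ fixed. For $k\ge2$, carry out the construction with $\e=1/k$ and with increasing test sets whose union is dense in the self-adjoint unit ball. Once the blocks and the functions $f_0,f_1,f_2$ are fixed, choose $\delta$ so small that all errors arising from (S1)--(S3) below are at most $1/k$. Take a solution from Proposition~\ref{prop:solution}, and put
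\[V_\alpha=\sum_jf_0(p_j)\otimes v_{j,\alpha}.\]
We use the same letters for the induced elements of $E_\omega$.

Each of $t_\alpha,w_\alpha,V_\alpha$ is a sum of $m+n+1$ terms, one for each tile $h_c$, to which Lemma~\ref{lem:reshape} applies. So these elements commute with $\theta(A)$, and the terms of $t_\alpha$ are monochromatic. By (S1), the terms of all the $w_\alpha$ are pairwise orthogonal. Hence the $w_\alpha$ are pairwise orthogonal positive contractions with $w_\alpha t_\alpha=t_\alpha$, and each $t_\alpha$ is monochromatic by Lemma~\ref{lem:move}.

The elements $g_i$ and $d$ commute with $\theta(A)$ by \eqref{eq:g} and (S3). Conditions (S1) and (S2) give $t_\alpha V_\alpha=V_\alpha$ and make the cross terms in $V_\alpha^*V_\alpha$ vanish. By (S2) and (S3),
\[V_\alpha^*V_\alpha=\Big[\sum_jf_0(p_j)^2\otimes K_j^{1/2}dK_j^{1/2}\Big]_k=\Big(\sum_ch_c\Big)d.\]

Pass to $\mathcal C(\theta)$, where $\sum_ch_c=\sum_ig_i=1$. Then $V_\alpha^*V_\alpha=d$. The argument of $\beta$ in \eqref{eq:z} is now a positive contraction, so
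\[\sum_{i=0}^n(z_i+s_i)=(1-w)+\sum_{i=0}^nw_{i-1}=1.\]
Since $n\ge1$, the indices $i-1$ and $i$ differ, and so $z_it_{(i,l)}=0$. By (S3) and (S4), $d$ commutes with $z_i$ and $z_i'=z_i(1-d)$ is monochromatic. In particular $z_i'$ commutes with $z_i$, is orthogonal to each $t_{(i,l)}$, and satisfies $z_i-z_i'\in\her(d)$. Corollary~\ref{cor:criterion} gives $\dn\theta\le n$.\qed

\section{Full extensions}\label{sec:full}

In case (ii) the defect need not be small. Fullness compensates for this by supplying arbitrarily large absorbing summands inside a copy of $\K$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $n$ be the right-hand side of \eqref{eq:main}. By Theorem~\ref{thm:sum} we may assume $1\le n<\infty$. A full extension is essential, so $E\subseteq M(J)$. The algebra
\[e_{11}\otimes E+\M_2(J)+\C1\]
is a unital full extension of $B^\sim$ by $\M_2(J)\cong J$, and it contains $E$ as a hereditary subalgebra. Corestricting a $^*$-homomorphism to a hereditary subalgebra preserves nuclear dimension (\cite[Proposition~1.6]{BGSW}). So we may assume $E$ is unital.

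Identify $\K$ with $1_D\otimes\K\subseteq J$. Let $\lambda\colon B\to M(\K)\subseteq M(J)$ be the infinite amplification of a faithful unital representation. We need two facts.

First, every c.p.c.\ map $B\to J$ is a point-norm limit of maps $v^*\lambda(\cdot)v$ with $v\in J$. This is Kasparov's theorem (\cite{Ka}).

Second, $J$ has the corona factorisation property (\cite{Ro}), so the unital full extension is unitally absorbing (\cite{EK,KN}). Thus there is a unitary $U\in\M_{1,2}(M(J))$ with $U(x\oplus\lambda\pi(x))U^*-x\in J$ for all $x\in E$. These differences can be made arbitrarily small on a finite set: the errors in $\M_2(J)$ almost vanish on a sufficiently distant tail of the amplification $\lambda$, and that tail absorbs a further copy of $\lambda$.

Put
\[E'=\{x\oplus y\in E\oplus M(\K):y-\lambda\pi(x)\in\K\},\qquad E''=E'+\M_2(J),\]
and let $\theta'=\theta\oplus\lambda\pi\theta\colon A\to E''$. The maps $\Ad(U)$ send $E''$ into $E$, and $\Ad(U)\circ\theta'$ approximates $\theta$. So it suffices to show $\dn\theta'\le n$.

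Lemma~\ref{lem:tiles} gives sequences of tiles $\bar h_0,\dots,\bar h_n\in B_\omega$ with sum $1$ in $\mathcal C(\pi\circ\theta)$. Lifting their order zero maps gives lifts $h_i\in E_\omega$. Choose $e_1,e_2\in J_\omega$ with $e_2e_1=e_1$ by going far along an almost idempotent quasicentral approximate unit at each coordinate. Using weak stability of order zero maps (\cite[Proposition~1.4]{WZ10}), we can arrange that:
\begin{itemize}
\item $e_1$ and $e_2$ commute with $E_0=\Cs(E,h_0,\dots,h_n)$, and $e_1$ is a unit for $J$;
\item each $(1-e_1)h_i$ commutes with $\theta(A)$, and $(1-e_1)(1-\sum_ih_i)\theta(A)=0$;
\item each map $(1-e_2)h_i\theta$ is monochromatic.
\end{itemize}
Take tiles $h_0',\dots,h_n'\in J_\omega$ for $\Cs(e_1E_0^\sim,e_2E_0^\sim)$ with $\sum_ie_1h_i'=e_1$. Put
\[x_i=(1-e_1)h_i+e_1h_i',\qquad x_i'=(1-e_2)h_i+e_1h_i',\qquad d=e_2-e_1.\]
Then $\sum_ix_i=1$ in $\mathcal C(\theta)$, the elements $x_i$ and $x_i'$ commute, and $0\le x_i-x_i'\le d$. The two terms of $x_i'$ are orthogonal, so $x_i'$ is monochromatic.

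As $d$ commutes with $E$ and annihilates $J$, the formula $\pi(x)\mapsto dx$ defines a map $B\to J_\omega$. It is induced by c.p.c.\ maps, since $B$ is nuclear. The first fact gives $v\in J_\omega$ with $v^*\lambda\pi(x)v=dx$ for all $x\in E$. Thus $v^*v=d$, and expanding $|\lambda\pi(x)v-vx|^2$ shows that $\lambda\pi(x)v=vx$. An approximate unit of $\K$ is also one for $J$. So there are positive contractions $t,\tilde w\in\K_\omega\cap\lambda(B)'$ with $tv=v$ and $\tilde wt=t$.

Fix $N$, let $\Omega$ be as in Section~\ref{sec:zero}, and identify $\lambda$ with $\bigoplus_{\alpha\in\Omega}\lambda$. Let $v_\alpha,t_\alpha,w_\alpha$ be the copies of $v,t,\tilde w$ in the summand $\alpha$. Place $v_\alpha$ in the $(2,1)$-corner of $\M_2(J)_\omega$, and $t_\alpha,w_\alpha$ in the $(2,2)$-corner. All of them commute with $\theta'(A)$. Define $s_i,w_i,w$ by the second line of \eqref{eq:tw}, and put
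\[y_i=(1-w)^{1/2}\lambda(\bar h_i)(1-w)^{1/2}+w_{i-1}-s_{i-1},\quad z_i=x_i\oplus y_i,\quad z_i'=x_i'\oplus y_i.\]

The elements $z_i$, $z_i'$ and $t_\alpha$ lie in $E'_\omega$, and $E'/(0\oplus\K)\cong E$. The images of $z_i'$ and $t_\alpha$ in $E_\omega$ are $x_i'$ and $0$. Corollary~\ref{cor:AF}, applied at each coordinate, therefore shows that $z_i'$ and $t_\alpha$ are monochromatic for $\theta'$. The hypotheses of Lemma~\ref{lem:absorb} hold with $d\oplus0$, and $\sum_i(z_i+s_i)=1$ in $\mathcal C(\theta')$. Corollary~\ref{cor:criterion} completes the proof.
\end{proof}

\begin{remark}
In both cases the absorbing summands lie in an ideal whose primitive ideal space is compact, and they are full in that ideal. This is what allows them to absorb every defect that arises there. For an ideal such as $C_0(\mathbb R)\otimes\K$ they would have to decay at infinity, and our argument gives only Theorem~\ref{thm:sum}. We leave open whether \eqref{eq:main} holds for all $^*$-homomorphisms into all extensions.
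\end{remark}

\end{document}
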